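\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{On the lower tail of the stochastic heat equation\\ with a L\'evy generator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Moreno Flores bounded the lower tail and the negative moments of the stochastic heat equation started from a delta mass. We extend his bounds to every symmetric L\'evy generator satisfying Dalang's condition, and we make them two-sided: both quantities are governed by a deterministic variational problem. For the fractional Laplacian of order $\alpha\in(1,2)$ we prove that the solution is smaller than $\e$ with probability $\exp\{-(c+o(1))\e^{-\kappa}\}$, where $\kappa=\frac{\alpha-1}{(\alpha+1)(2\alpha-1)}$, and we identify $c$. The logarithm of the solution thus has a doubly exponential lower tail, and not the tail of exponent $3-1/\alpha$ suggested by Corwin and Ghosal.
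\end{abstract}

By a theorem of Mueller \cite{Mu}, nontrivial non-negative solutions $\Z$ of the Stochastic Heat Equation (SHE) do not vanish at positive times. The quantitative form of this fact is an estimate on $\PP[\Z(t,x)<e^{-r}]$. Mueller and Nualart \cite{MN} obtained the bound $\exp\{-r^{3/2-\e}\}$. Moreno Flores \cite{MF} treated $\Z$ as the partition function of a directed polymer and used Gaussian concentration, as in \cite{CH}, to reach $\exp\{-cr^2\}$ for the delta initial condition. Hu and L\^e \cite{HL} carried his argument over to coloured noises. For the Laplacian and white noise the true behaviour is now known. Corwin and Ghosal \cite{CG1} found the exponent $5/2$ with its constant, Cafasso and Claeys \cite{CC} refined their result, and Pu \cite{Pu} obtained the constant for flat data. These upper bounds all rest on an exact formula for the law of $\Z$.

No such formula is known when the polymer is allowed to jump. For the fractional Laplacian of order $\alpha$, strict positivity is due to Chen and Kim \cite{CK}. The best tail bound we are aware of, by Chen, Hu and Nualart \cite{CHN}, has exponent $2-1/\alpha$ in $r$. In a footnote to \cite[Section 1.3]{CG2}, Corwin and Ghosal suggested that the method of \cite{MF} might give the exponent $2$, and that the true exponent might be $3-1/\alpha$.

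We show that a refinement of the concentration argument gives matching upper and lower bounds for every symmetric L\'evy generator. The main idea is to write the path as a sum of independent L\'evy processes. One of them is tilted so that it spreads out as much as possible, while another, much slower, is kept in order to average the white noise. The variational problem that appears is the one of optimal fluctuation theory \cite{KK,MKV}, which Lin and Tsai \cite{LT} justified for the Laplacian at short times.

\section{Results}

Let $X$ be a symmetric L\'evy process on $\R$ started at $0$, with law $P$, generator $\mathcal L$ and $E[e^{i\xi X_s}]=e^{-s\psi(\xi)}$. Our only standing assumption is Dalang's condition \cite{Da}, the usual requirement for a function-valued solution:
\begin{equation}\label{dalang}
\int_\R\frac{d\xi}{1+\psi(\xi)}<\infty .
\end{equation}
Let $\W$ be a space-time white noise, with law $\PP$, and let $\Z$ solve
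\begin{equation}\label{she}
\partial_t\Z=\mathcal L\Z+\Z\,\W,\qquad \Z(0,\cdot)=\delta_0 .
\end{equation}
For $0\le h\in L^2(\R_+\times\R)$, let $v^h$ be the Feynman--Kac solution of $\partial_tv=\mathcal Lv-hv$ with $v(0,\cdot)=\delta_0$. Norms without a subscript are $L^2$ norms. We fix $t>0$ and $x\in\R$ throughout, and set
\[
\Psi(r)=\inf\big\{\tfrac12\|h\|^2:\ v^h(t,x)\le e^{-r}\big\},\qquad
\Phi(p)=\sup_{h}\big\{-p\log v^h(t,x)-\tfrac12\|h\|^2\big\}.
\]

\begin{theorem}\label{main}
For every $\e\in(0,1)$ there is $C<\infty$ such that, for all $r\in\R$,
\begin{equation}\label{tail}
(1-\e)\,\Psi(r-C)\ \le\ -\log\PP\big[\Z(t,x)<e^{-r}\big]\ \le\ (1+\e)\,\Psi(r+1)+C .
\end{equation}
All negative moments of $\Z(t,x)$ are finite, and
\begin{equation}\label{moments}
\log\EE\,\Z(t,x)^{-p}\sim\Phi(p)\qquad\text{as }p\to\infty .
\end{equation}
\end{theorem}

For the fractional Laplacian $\Psi$ grows exponentially, so the shifts in \eqref{tail} lose a constant factor. Our second theorem finds the exact asymptotics in this case. Let $\psi(\xi)=|\xi|^\alpha$ with $1<\alpha<2$, and let $\nu(z)=c_\alpha|z|^{-1-\alpha}$ be the L\'evy density. Let $U_R(t)$ be the total mass at time $t$ of the solution of the SHE started from $\one_{[0,R]}$. Define
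\begin{gather*}
A=\inf\Big\{\tfrac12\|h\|^2:\ \int_0^\infty\|v^h(s,\cdot)\|_1\,ds\le1\Big\},\\
\Lambda_t(\theta)=-\lim_{R\to\infty}\frac1R\log\EE\,e^{-\theta U_R(t)},\qquad
B=\int_\R\Lambda_t\big(\nu(y)^2\big)\,dy .
\end{gather*}

\begin{theorem}\label{stable}
Let $\mathcal L=-(-\Delta)^{\alpha/2}$ with $1<\alpha<2$. The limit $\Lambda_t$ exists, $A$ and $B$ lie in $(0,\infty)$, and
\[
-\log\PP[\Z(t,x)<\e]\sim\frac1\kappa\Big(\frac K\e\Big)^{\kappa}\qquad\text{as }\e\downarrow0,
\]
where
\[
\kappa=\frac{\alpha-1}{(\alpha+1)(2\alpha-1)},\qquad
K=\Big(\frac{(\alpha-1)A}{\alpha}\Big)^{\frac{2\alpha}{\alpha-1}}\Big(\frac{B}{2\alpha+2}\Big)^{2\alpha+2}.
\]
\end{theorem}

When long jumps are rarer, the answer is completely explicit.

\begin{theorem}\label{light}
Suppose that $\int e^{-s\psi(\xi)}d\xi=O(s^{-\vartheta})$ as $s\downarrow0$, for some $\vartheta<1$. Suppose also that, outside a compact set, the L\'evy measure has a density $\nu$ with $-\log\nu(z)\sim c|z|^\chi$ as $|z|\to\infty$, where $c>0$ and $0<\chi\le1$. Then, as $r\to\infty$,
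\[
-\log\PP\big[\Z(t,x)<e^{-r}\big]\sim\frac1{2t}\int_\R(r-2c|z|^\chi)_+^2\,dz
=\frac{2\chi^2}{(\chi+1)(2\chi+1)}\,\frac{r^{2+1/\chi}}{t\,(2c)^{1/\chi}} .
\]
\end{theorem}

\begin{remark}\label{rem}
Some comments on these statements.
\begin{enumerate}
\item Jensen's inequality gives $v^h(t,x)\ge ce^{-C\|h\|}$, and hence $\Psi(r)\ge c(r-C)_+^2$ and $\Phi(p)\le C(p+p^2)$. So, at each point $(t,x)$, Theorem \ref{main} contains both bounds of \cite[Theorem 1\,a)]{MF} and extends them to all symmetric generators satisfying \eqref{dalang}. In particular $\Z(t,x)>0$ almost surely. If $\Psi$ is regularly varying, then \eqref{tail} says that the middle term is asymptotic to $\Psi(r)$. For $\mathcal L=\frac12\Delta$ the resulting asymptotics are already in \cite{CG1}.
\item Here is the picture behind $\kappa$. The noise reduces to $\tau$ the time that the polymer can spend near each endpoint, at cost $\tau^{-(1-1/\alpha)}$. It also spoils an interval of length $R$, at cost $R$. The remaining paths jump at once to distance $R$ and jump back at the last moment, and their weight is $\tau^2R^{-1-2\alpha}$. Setting this weight equal to $\e$ and balancing the costs gives $\e^{-\kappa}$.
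\item The first inequality in \eqref{tail} holds for the solution started from any non-zero non-negative measure; see the end of Section \ref{sec-main}. With Theorem \ref{stable}, this gives the bound $\exp\{-c\e^{-\kappa}\}$ for every such solution of the fractional SHE. Thus the exponent $3-1/\alpha$ fails for all initial data.
\item Theorem \ref{light} applies with $\chi=1$ to the relativistic symbol $\psi(\xi)=(\xi^2+c^2)^{\alpha/2}-c^\alpha$, $1<\alpha<2$. The asymptotics are then $r^3/(6ct)$.
\item We have no closed form for $A$ or $B$, and we do not treat non-symmetric generators. Nor do we revisit positivity at all points simultaneously, which is known for the Laplacian and its fractional powers \cite{Mu,MF,CK}.
\end{enumerate}
\end{remark}

Section \ref{sec-pre} sets up the polymers and the Gaussian inequalities. The three theorems are proved in Sections \ref{sec-main}, \ref{sec-stable} and \ref{sec-light}. The overlap estimates are collected in the appendix.

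\section{Some preliminaries}\label{sec-pre}

\subsection{L\'evy polymers}

By \eqref{dalang}, $X_s$ has a continuous density $g_s\le g_s(0)$, and $\|g_s\|^2=g_{2s}(0)$. The function $s\mapsto g_s(0)$ is continuous, non-increasing and integrable at $0$. In particular $s\,g_s(0)\to0$ as $s\downarrow0$. The process is symmetric and has a Gaussian part or arbitrarily small jumps, so $X_s$ has full support. Hence $g_s=g_{s/2}*g_{s/2}$ is positive everywhere. Moreover,
\begin{equation}\label{amalgam}
\sum_{i\in\mathbf Z}\ \sup_{[i-1,i+1]}g_s<\infty .
\end{equation}
Indeed, let $\tilde X$ be $X$ without its jumps larger than $1$. Its density is bounded and satisfies $\tilde g_s(y)\le2\tilde g_{s/2}(0)P[|\tilde X_{s/2}|\ge|y|/2]\le C/(1+y^2)$, and $g_s$ is an average of translates of $\tilde g_s$.

A \emph{path} $\gamma$ is a c\`adl\`ag function on a compact time interval, and we write $h(\gamma)=\int h(s,\gamma_s)\,ds$. Let $P^u_y$ be the law of $y+X$ on $[0,u]$. Let $P^u_{y,z}$ be the bridge measure from $y$ to $z$, normalized to have mass $g_u(z-y)$. Thus $v^h(u,z)=\int e^{-h(\gamma)}P^u_{0,z}(d\gamma)$. For $0\le f,f'\in L^2(\R)$ put
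\[
m^u_{f,f'}=\iint f(y)f'(z)\,P^u_{y,z}\,dy\,dz .
\]
Its total mass satisfies $|m^u_{f,f'}|\le\|f\|\,\|f'\|$.

Let $m$ be a finite measure on paths whose time intervals lie in a fixed bounded set. For $s_1<\dots<s_n$, let $f_n(s_1,\dots,s_n;\cdot)$ be the density of $(\gamma_{s_1},\dots,\gamma_{s_n})$ under $m$, on the set of paths defined at these times. We call $m$ \emph{admissible} if these densities exist and $\sum_nc^n\|f_n\|^2<\infty$ for all $c$. Its partition function is then
\[
\Z(m)=|m|+\sum_{n\ge1}I_n(f_n),
\]
where $I_n$ is the iterated It\^o integral against $\W$. All the measures below are admissible, by Lemma \ref{admissible}. The chaos expansion of \eqref{she} reads $\Z(t,x)=\Z(P^t_{0,x})$. The variable $\Z(m)$ depends only on the noise in the region occupied by the paths.

For $h\in L^2$, write $\mathcal E(h)=\exp\{\W(h)-\frac12\|h\|^2\}$, and let $\PP_h=\mathcal E(-h)\PP$ be the law of $\W-h$. Term by term,
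\begin{equation}\label{shift}
\EE_h\,\Z(m)=\int e^{-h(\gamma)}\,m(d\gamma).
\end{equation}

Put $T=t/2$. The bridge $P^t_{0,x}$ is invariant under the reflection $(s,y)\mapsto(t-s,x-y)$. If $h\ge0$ vanishes after time $T$, we set $h^*(s,y)=h(s,y)+h(t-s,x-y)$ for $s\le t$. Then
\begin{equation}\label{reflect}
\tfrac12\|h^*\|^2=\|h\|^2,\qquad v^{h^*}(t,x)=\int v^h(T,y)\,v^h(T,x-y)\,dy\le\|v^h(T,\cdot)\|^2 .
\end{equation}

Finally we regularize. A \emph{mollifier} is a smooth, even, compactly supported probability density $\phi$. Let $\phi_\gamma(s,y)=\phi(y-\gamma_s)$, extended by zero outside the time interval of $\gamma$. The overlap and the regularized partition function are
\[
L(\gamma,\gamma')=\langle\phi_\gamma,\phi_{\gamma'}\rangle=\int(\phi*\phi)(\gamma_s-\gamma'_s)\,ds,\qquad Z(m)=\int\mathcal E(\phi_\gamma)\,m(d\gamma).
\]
The chaos kernels of $Z(m)$ are the $f_n$, convolved with $\phi$ in each space variable. As $\phi$ shrinks to $\delta_0$, we therefore have $Z(m)\to\Z(m)$ in $L^2$. By hypercontractivity the convergence holds in every $L^q$ with $q<\infty$.

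\subsection{Gaussian inequalities}

We use concentration in the following form, which goes back to Bobkov and G\"otze \cite{BG}.

\begin{lemma}\label{convex}
Let $F$ be an integrable function of $\W$ such that $h\mapsto F(\W+h)$ is convex and differentiable on $L^2$, with uniformly bounded gradient. Then, for $p>0$,
\[
\log\EE\,e^{-pF}\le-p\,\EE F+\tfrac12p^2\,\EE\|\nabla F\|^2 .
\]
\end{lemma}

\begin{proof}
By conditioning on finitely many coordinates and using Fatou's lemma, we may assume that $F$ is a function of a standard Gaussian vector $\zeta$. The dual form \cite{BG} of Talagrand's transport inequality \cite{Ta} states that
\[
\EE\exp\Big\{\inf_y\big[G(y)+\tfrac12|\zeta-y|^2\big]\Big\}\le e^{\EE G(\zeta)}
\]
for integrable $G$. Take $G=-pF+\frac12p^2|\nabla F|^2$. By convexity, for every $y$,
\[
-pF(\zeta)\le-pF(y)+p|\nabla F(y)|\,|\zeta-y|\le G(y)+\tfrac12|\zeta-y|^2 .\qedhere
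\]
\end{proof}

Adding a non-negative function to the noise increases every $Z(m)$. Hence, if $G\ge0$ is a non-increasing function of some of the $Z(m)$, the Cameron--Martin formula gives
\begin{equation}\label{monotone}
\EE[\mathcal E(h)\,G]\le\EE\,G\qquad\text{for all }h\ge0 .
\end{equation}
For probability measures $m$ and $m'$, the quenched overlap is
\[
\langle L\rangle_{m,m'}=\frac1{Z(m)Z(m')}\iint L(\gamma,\gamma')\,\mathcal E(\phi_\gamma)\,\mathcal E(\phi_{\gamma'})\,m(d\gamma)\,m'(d\gamma').
\]
It equals the inner product of $\nabla\log Z(m)$ and $\nabla\log Z(m')$.

\begin{lemma}\label{quenched}
$a)$ $\EE\langle L\rangle_{m,m'}\le\big(\EE Z(m)^{-2}\,\EE Z(m')^{-2}\big)^{1/2}\,(m\otimes m')[Le^L]$.

$b)$ If $m^{\otimes2}[Le^L]\le k\le10^{-2}$, then $\EE Z(m)^{-2}\le e^{4\sqrt k}$ and $\EE\log Z(m)\ge-1$.
\end{lemma}

\begin{proof}
For $a)$, write $\mathcal E(\phi_\gamma)\mathcal E(\phi_{\gamma'})=e^{L(\gamma,\gamma')}\mathcal E(\phi_\gamma+\phi_{\gamma'})$. Then apply \eqref{monotone} and the Cauchy--Schwarz inequality.

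For $b)$, let $N=\EE Z(m)^{-2}$. The variance of $Z(m)$ is $m^{\otimes2}[e^L-1]\le k$. Since $-\log z\le(1-z)/z$, we get $-\EE\log Z(m)\le\sqrt{kN}$. Lemma \ref{convex} with $p=2$ and part $a)$ now give
\[
\log N\le2\sqrt{kN}+2kN .
\]
This excludes the value $N=2$. The same inequality holds when $\phi$ is replaced by $\beta\phi$ with $0\le\beta\le1$. The corresponding $N$ equals $1$ at $\beta=0$. It is finite and continuous in $\beta$ by dominated convergence, because Jensen's inequality bounds $Z(m)$ below by $\exp\{-|\W(\int\phi_\gamma\,dm)|-C_\phi\}$. Hence $N<2$, and both claims follow.
\end{proof}

For Theorem \ref{stable} we work with $\Gamma(m)=-\log\EE\,e^{-\Z(m)}$. This is non-decreasing in $m$. It is additive over measures whose paths occupy disjoint regions, by independence.

\begin{lemma}\label{gamma}
For admissible $m,m'$ and $h\in L^2$,
\[
\Gamma(m+m')\le\Gamma(m)+|m'|,\qquad\Gamma(m)\le\tfrac12\|h\|^2+\int e^{-h(\gamma)}\,m(d\gamma).
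\]
\end{lemma}

\begin{proof}
By \eqref{monotone}, $\EE[Z(m')e^{-Z(m)}]\le|m'|\,\EE e^{-Z(m)}$, and this passes to the limit. Jensen's inequality under the probability proportional to $e^{-\Z(m)}\PP$ gives the first bound. Jensen's inequality under $\PP_h$, together with \eqref{shift}, gives the second.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}

Let $Q$ be a probability measure on paths defined on $[0,T']$. We write $H(Q)$ for its relative entropy with respect to $P_0^{T'}$, and $S(Q)$ for the Shannon entropy of the integer nearest to $\gamma_{T'}$. We call $Q$ \emph{symmetric} if it is invariant under $\gamma\mapsto-\gamma$.

\begin{proposition}\label{key}
For every $\e>0$ there are $T'\in(0,T)$ and $C<\infty$ such that, for every mollifier, every $p>0$ and every symmetric $Q$,
\[
\log\EE\,Z(P^t_{0,x})^{-p}\le p\,\big(2H(Q)+S(Q)+C\big)+(1+\e)\,p^2\,Q^{\otimes2}[L].
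\]
The same $T'$ and $C$ serve for all $x$ in a compact set.
\end{proposition}

\begin{proof}
We may assume that $H(Q)$ and $S(Q)$ are finite.

\emph{Step 1: parameters.} Since $s\,g_s(0)\to0$, there are arbitrarily small $\theta>0$ with
\begin{equation}\label{record}
s\,g_s(0)\le\theta\,g_\theta(0)\qquad\text{for all }s\le\theta .
\end{equation}
Take $\eta_0\in(0,1/4)$, and then such a $\theta\le\eta_0T/2$. Put
\[
n=\lfloor\eta_0T/\theta\rfloor,\qquad\eta=n\theta/T\in[\eta_0/2,\eta_0],\qquad T'=(1-2\eta)T,\qquad\ell=\frac1\eta\int_0^\theta g_{2s}(0)\,ds .
\]
Let $C_0\ge1$ be the constant of Lemma \ref{overlap}. Choosing first $\eta_0$ and then $\theta$ small, we arrange that
\begin{equation}\label{choice}
C_0\ell\le10^{-2},\qquad e^{4\sqrt{C_0\ell}}\,\frac{1+C_0\ell}{1-2\eta}\le1+\e .
\end{equation}
Fix $d>0$ such that $g_\theta\ge g_\theta(0)/2$ on $[-d,d]$. Cut $[0,T]$ into $n$ blocks of length $\theta/\eta$.

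\emph{Step 2: splitting the path.} On $[0,T]$, realize $X$ as a sum $X^1+X^2+X^3$ of independent L\'evy processes with exponents $(1-2\eta)\psi$, $\eta\psi$ and $\eta\psi$. Let $D_k$ be the increment of $X^3$ over the $k$th block. Put $\omega=(X^1,X^2,D_1,\dots,D_n)$ and call its law $\pi_0$. The endpoint $X_T$ is a function of $\omega$. Given $\omega$, the restrictions of $X$ to the blocks are independent. The $k$th restriction has the law $m_{k,\omega}$ of $\sigma+Y$, where
\[
\sigma_s=X^1_s+X^2_s+D_1+\dots+D_{k-1}
\]
and $Y$ is a bridge of $X^3$ from $0$ to $D_k$. Therefore, if $Z_1(y)=Z(P^T_{0,y})$, the measure $Z_1(y)\,dy$ is the image under $\omega\mapsto X_T$ of $\prod_kZ(m_{k,\omega})\,\pi_0(d\omega)$.

We now define a second law $\pi$ for $\omega$, again with independent components:
\begin{itemize}
\item $X^1_s=\gamma_{(1-2\eta)s}$, where $\gamma$ has law $Q$;
\item $X^2$ is a bridge of its original law, with an endpoint uniform on $[x/2-1,x/2+1]$;
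\item each $D_k$ is uniform on $[-d,d]$.
\end{itemize}
The transition densities are continuous and positive, so the relative entropy of $\pi$ with respect to $\pi_0$ is at most $H(Q)+C$.

Let $\varrho$ be the density of $X_T$ under $\pi$. Then $\varrho\le1/2$ and $\varrho(x-y)=\varrho(y)$. Given the integer nearest to $\gamma_{T'}$, the point $X_T$ lies in an interval of bounded length. Hence $0\le-\int\varrho\log\varrho\le S(Q)+C$. Relative entropy decreases when we pass to images, so
\begin{equation}\label{half}
\int\varrho\log\frac{Z_1}\varrho\ \ge\ F-H(Q)-C,\qquad\text{where }F=\sum_{k=1}^n\int\log Z(m_{k,\omega})\,\pi(d\omega).
\end{equation}

\emph{Step 3: concentration of $F$.} The function $F$ satisfies the assumptions of Lemma \ref{convex}. By Lemma \ref{overlap}\,$a)$ and Lemma \ref{quenched}\,$b)$, we have $\EE F\ge-n$ and $\EE Z(m_{k,\omega})^{-2}\le e^{4\sqrt{C_0\ell}}$. Gradients coming from different blocks are orthogonal. Lemma \ref{quenched}\,$a)$ and Lemma \ref{overlap}\,$b)$ therefore give
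\begin{align*}
\EE\|\nabla F\|^2&=\sum_k\iint\EE\langle L\rangle_{m_{k,\omega},m_{k,\omega'}}\,\pi(d\omega)\,\pi(d\omega')\\
&\le e^{4\sqrt{C_0\ell}}\,(1+C_0\ell)\int_0^T\pi^{\otimes2}\big[(\phi*\phi)(\sigma_s-\sigma'_s)\big]\,ds .
\end{align*}
Under $\pi$, the variable $\sigma_s-X^1_s$ is independent of $X^1_s$. By \eqref{posdef}, the last integral can only increase if $\sigma$ is replaced by $X^1$, and it then equals $Q^{\otimes2}[L]/(1-2\eta)$. By \eqref{choice} and Lemma \ref{convex},
\begin{equation}\label{Fbound}
\log\EE\,e^{-pF}\le np+\tfrac12(1+\e)\,p^2\,Q^{\otimes2}[L].
\end{equation}

\emph{Step 4: joining the two halves.} By reflection, $Z(P^t_{0,x})=\int Z_1(y)Z_2(x-y)\,dy$, where $Z_2$ is an independent copy of $Z_1$. Jensen's inequality, the symmetry of $\varrho$ and \eqref{half} yield
\[
\log Z(P^t_{0,x})\ge\int\varrho\log\frac{Z_1}\varrho+\int\varrho\log\frac{Z_2}\varrho+\int\varrho\log\varrho\ \ge\ F+F'-2H(Q)-S(Q)-C ,
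\]
where $F'$ is an independent copy of $F$. We conclude by \eqref{Fbound}.
\end{proof}

The next lemma chooses $Q$.

\begin{lemma}\label{dual}
Let $0<T'<T$. There is $C<\infty$ such that, for every mollifier and every $p>0$, some symmetric $Q$ satisfies
\[
p\,\big(2H(Q)+S(Q)\big)+p^2\,Q^{\otimes2}[L]\le\Phi(p)+Cp .
\]
\end{lemma}

\begin{proof}
Let $i(\gamma)$ be the integer nearest to $\gamma_{T'}$. For $\varphi\in L^2([0,T']\times\R)$, set
\[
w_i=\int e^{-\langle\varphi,\phi_\gamma\rangle}\,\one_{\{i(\gamma)=i\}}\,P_0^{T'}(d\gamma),\qquad V(\varphi)=\log\sum_iw_i^2 .
\]
The function $V$ is the logarithm of a Laplace transform over pairs of paths, and the $\phi_\gamma$ have a common norm. So $V$ is convex, Lipschitz and differentiable. Let $\varphi$ be the unique minimizer of $pV(\varphi)+\|\varphi\|^2$. By uniqueness it is even in space. Define
\[
Q(d\gamma)=e^{-V}\,e^{-\langle\varphi,\phi_\gamma\rangle}\,w_{i(\gamma)}\,P_0^{T'}(d\gamma).
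\]
This is a symmetric probability measure. The first order condition reads $\varphi=p\int\phi_\gamma\,Q(d\gamma)$. In particular $\varphi\ge0$ and $p^2Q^{\otimes2}[L]=\|\varphi\|^2$.

We have $Q[i(\gamma)=i]=e^{-V}w_i^2$. Since $\sum_iw_i<\infty$, the variable $\log w_{i(\gamma)}$ is $Q$-integrable, and
\[
H(Q)=-V-\|\varphi\|^2/p+Q[\log w_{i(\gamma)}],\qquad S(Q)=V-2Q[\log w_{i(\gamma)}].
\]
The left side of the claimed inequality thus equals $-pV-\|\varphi\|^2$.

Let $h(s,\cdot)=\phi*\varphi(s,\cdot)$ for $s\le T'$, and $h=0$ afterwards. Then $\|h\|\le\|\varphi\|$, and $w_i$ is the integral of $v^h(T',\cdot)$ over $[i-\frac12,i+\frac12]$. By \eqref{reflect}, \eqref{amalgam} and Young's inequality on $\mathbf Z$,
\[
v^{h^*}(t,x)\le\iint g_{2(T-T')}(y-z)\,v^h(T',y)\,v^h(T',z)\,dy\,dz\le Ce^{V}.
\]
Testing the supremum that defines $\Phi$ with $h^*$ gives $\Phi(p)\ge-pV-\|\varphi\|^2-Cp$.
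\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\Psi$ is finite, as one sees by taking $h=N\one_{[0,t]\times[-N,N]}$ with $N$ large. It is non-decreasing, and it is convex because $h\mapsto\log v^h(t,x)$ is convex. Since $\Phi(p)=\sup_r\{pr-\Psi(r)\}$, it follows that
\begin{equation}\label{legendre}
\Psi(r)=\sup_{p\ge0}\{pr-\Phi(p)\},\qquad\lim_{p\to\infty}\Phi(p)/p=\infty .
\end{equation}
Also $\Phi$ is finite. Indeed, the first chaos kernel of the bridge is in $L^2$, so Jensen's inequality gives $v^h(t,x)\ge g_t(x)e^{-C\|h\|}$.

Apply Proposition \ref{key} to the measure $Q$ that Lemma \ref{dual} provides for the parameter $(1+\e)p$, and also to the one it provides for $p$. Recall that $H(Q),S(Q)\ge0$. After removing the mollifier by Fatou's lemma, we get
\begin{equation}\label{mom-upper}
\log\EE\,\Z(t,x)^{-p}\le Cp+\min\Big\{\frac{\Phi((1+\e)p)}{1+\e},\ (1+\e)\Phi(p)\Big\}.
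\end{equation}
The first of these bounds, Markov's inequality and \eqref{legendre} give
\[
-\log\PP[\Z(t,x)<e^{-r}]\ge\Psi(r-C)/(1+\e).
\]
This proves the first inequality in \eqref{tail}.

The opposite bounds come from the usual change of measure, used for instance in \cite{Pu}. By \eqref{shift} and Jensen's inequality under $\PP_h$,
\[
\log\EE\,\Z(t,x)^{-p}\ge-p\log v^h(t,x)-\tfrac12\|h\|^2 .
\]
So $\log\EE\,\Z(t,x)^{-p}\ge\Phi(p)$. With \eqref{legendre} and \eqref{mom-upper}, this proves \eqref{moments}.

Finally, suppose that $v^h(t,x)\le e^{-r-1}$, and let $\Omega=\{\Z(t,x)<e^{-r}\}$. By the inequalities of Markov and H\"older,
\[
\tfrac12\le\PP_h[\Omega]\le e^{\e\|h\|^2/2}\;\PP[\Omega]^{\e/(1+\e)} .
\]
Optimizing over $h$ gives the second inequality in \eqref{tail}.
\end{proof}

Because Proposition \ref{key} is locally uniform in $x$, the right side of \eqref{mom-upper} also bounds $\log\EE\,\Z(P^t_{y,x})^{-p}$ for all $y$ in a compact set, after enlarging $C$. The solution started from a measure $\mu$ is $\int\Z(P^t_{y,x})\,\mu(dy)$. Restricting $\mu$ to a compact set that it charges and using Jensen's inequality, we obtain \eqref{mom-upper} for this solution too. This justifies item 3 of Remark \ref{rem}.

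\section{Proof of Theorem \ref{stable}}\label{sec-stable}

Set $a=1-1/\alpha$, $b=1/(2\alpha+2)$ and $\lambda=\kappa/(1+\kappa)$. Then $1/\lambda=2/a+1/b$ and $K=(aA)^{2/a}(bB)^{1/b}$.

We use de Bruijn's Tauberian theorem \cite[Theorem 4.12.9]{BGT}. For a positive random variable $\Xi$, it states that $-\log\PP[\Xi<\e]\sim\kappa^{-1}(K/\e)^\kappa$ as $\e\downarrow0$ if and only if $-\log\EE e^{-q\Xi}\sim\lambda^{-1}(Kq)^\lambda$ as $q\to\infty$. It therefore suffices to prove that
\begin{equation}\label{goal}
\Gamma(qP^t_{0,x})\sim\min_{\tau>0}\big\{2A\tau^{-a}+B(q\tau^2)^b\big\}=\lambda^{-1}(Kq)^\lambda .
\end{equation}
The equality is the weighted arithmetic-geometric mean inequality.

\subsection{Far from the endpoints}

For a bounded interval $J$, let $m^u_J$ be the restriction of $\int_JP^u_y\,dy$ to the paths that stay in $J$.

\begin{lemma}\label{far}
For $0<u\le t$ and $\theta>0$, the limit $\Lambda_u(\theta)$ exists and has the following properties.

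$a)$ $|J|\Lambda_u(\theta)-C\theta\le\Gamma(\theta m^u_J)\le|J|\Lambda_u(\theta)$, where $C$ depends only on $\alpha$ and $t$.

$b)$ $\Lambda_u(\theta)$ is continuous and non-increasing in $u$. It is non-decreasing and $1$-Lipschitz in $\theta$, and
\[
0<\Lambda_u(\theta)\le\min\big\{\theta,\ 1+(\log_+\theta)^2/(2u)\big\}.
\]
In particular $0<B<\infty$, and $\int\Lambda_u(\nu^2)\to B$ as $u\uparrow t$.

$c)$ If $0\le f\in L^2(\R)$ and $f_R=f(\cdot/R)$, then $R^{-1}\Gamma(m^u_{f_R,f_R})\to\int\Lambda_u(f^2)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Under $\int_\R P^u_y\,dy$, the paths that visit both sides of a given point have mass at most $C=2E\sup_{s\le t}|X_s|$. This is finite because $\alpha>1$. Let $G(R)=\Gamma(\theta m^u_{[0,R]})$. Additivity and Lemma \ref{gamma} give
\[
G(R)+G(R')\le G(R+R')\le G(R)+G(R')+C\theta .
\]
By Fekete's lemma, $G(R)/R$ converges to $\sup_RG(R)/R=\inf_R(G(R)+C\theta)/R$, which is positive. Now $U_R(u)=\Z(\int_0^RP^u_y\,dy)$, so $-\log\EE e^{-\theta U_R(u)}$ differs from $G(R)$ by at most $2C\theta$. This proves $a)$, and it shows that the limit defining $\Lambda_u(\theta)$ is uniform in $u\le t$.

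The process $U_R$ is a continuous martingale, which gives the continuity and monotonicity in $u$. The dependence on $\theta$ and the bound $\Lambda_u(\theta)\le\theta$ follow from the first part of Lemma \ref{gamma}. Its second part, with $h=u^{-1}\log_+\theta$ on $[0,u]\times[0,R]$, gives the remaining bound. The claims on $B$ follow by dominated convergence.

For $c)$, suppose first that $f=\sum_jc_j\one_{J_j}$, with finitely many disjoint intervals. Then $m^u_{f_R,f_R}$ exceeds $\sum_jc_j^2m^u_{RJ_j}$ by a measure whose mass is bounded in $R$, and $a)$ applies. By Lemma \ref{gamma} and part $b)$, both sides are locally Lipschitz in $f\in L^2$, uniformly in $R$. The general case follows by density.
\end{proof}

\subsection{Near the endpoints}

Given $\rho>0$, let $\nu_\rho=\nu\one_{\{|z|>\rho\}}$, and let $v_0\le v^h$ be the contribution to $v^h$ of the paths with no jump larger than $\rho$. Decomposing at the first such jump and ignoring the killing afterwards, we get
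\begin{equation}\label{jump}
v^h(u)\le v_0(u)+\int_0^uv_0(s)*\nu_\rho*g_{u-s}\,ds .
\end{equation}
If $\tilde X$ is $X$ without these jumps, Doob's inequality applied to $e^{\pm\tilde X/\rho}$ gives
\begin{equation}\label{doob}
P\big[\sup\nolimits_{s\le u}|\tilde X_s|>r\big]\le2\exp\{-r/\rho+Cu\rho^{-\alpha}\}.
\end{equation}
We also need the scaling $h_\tau(s,y)=\tau^{-1}h(s/\tau,y/\tau^{1/\alpha})$. It multiplies $\|h\|^2$ by $\tau^{-a}$, and it multiplies $\int_0^\infty\|v^h(s)\|_1\,ds$ by $\tau$.

Let $M_s$ be the partition function of $P^s_0$ restricted to the paths that stay in $[-1,1]$. Put $\T=\int_0^{t/3}M_s\,ds$.

\begin{lemma}\label{near}
We have $0<A<\infty$, and $\EE\exp\{A'\T^{-a}\}<\infty$ for every $A'<A$.
\end{lemma}

\begin{proof}
\emph{Step 1: $0<A<\infty$.} Jensen's inequality gives $\int_0^2\|v^h(s)\|_1\,ds\ge2e^{-C\|h\|}$, so $A>0$.

Now fix $1/\alpha<\beta_1<\beta_2<1$. For each $k\ge1$, let $h=k2^{-k}$ on $[2^k,2^{k+1})\times[-2^{\beta_2k},2^{\beta_2k}]$, and let $h=0$ elsewhere. Then $h\in L^2$. Write $I(u)=\int_0^u\|v^h(s)\|_1\,ds$. With $u=2^{k+1}$ and $\rho=2^{\beta_1k}$, the bounds \eqref{jump} and \eqref{doob} give
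\[
\|v^h(u)\|_1\le Ce^{-k}+C\rho^{-\alpha}I(u).
\]
The mass $\|v^h(s)\|_1$ is non-increasing in $s$. Hence
\[
I(2u)\le\big(1+C2^{(1-\alpha\beta_1)k}\big)I(u)+C(2/e)^k .
\]
It follows that $I(\infty)<\infty$, and so $A<\infty$ by scaling.

\emph{Step 2: truncation.} Let $m_N$ be the restriction of $\int_0^NP^s_0\,ds$ to the paths that stay in $[-N,N]$. Let $A_N$ be the infimum of $\frac12\|h\|^2$ over all $h\in L^2$ with $\int e^{-h(\gamma)}m_N(d\gamma)\le1$. Replacing $h$ by $h_+$, we may restrict this infimum to $h\ge0$.

We claim that $\sup_NA_N\ge A$. Suppose that $A''>\sup_NA_N$. The sets
\[
\Big\{h\ge0:\ \tfrac12\|h\|^2\le A'',\ \int e^{-h(\gamma)}\,m_N(d\gamma)\le1\Big\}
\]
are non-empty, decreasing in $N$, convex, closed and bounded. By weak compactness they have a common point. By monotone convergence this point is allowed in the definition of $A$. Thus $A\le A''$, which proves the claim.

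\emph{Step 3: weak noise.} Let $f_n$ be the kernels of $m_N$, and put $\Xi_\beta=|m_N|+\sum_n\beta^nI_n(f_n)$. By scaling, for small $\tau$ the variable $\T/\tau$ dominates a copy of $\Xi_\beta$ with $\beta^2=\tau^a$. By Step 2, it is enough to show that, for each $N$ and each $c\in(0,1)$,
\begin{equation}\label{weak}
\limsup_{\beta\downarrow0}\beta^2\log\PP[\Xi_\beta<c]\le-A_N .
\end{equation}
This is a large deviation bound for Wiener chaos, of the kind used in \cite{LT}. Here is a short proof.

Let $(e_i)$ be an orthonormal basis of $L^2([0,N]\times\R)$ made of bounded functions. Put $\zeta_i=\W(e_i)$ and $\Xi^d_\beta=\EE[\Xi_\beta\,|\,\zeta_1,\dots,\zeta_d]$. By hypercontractivity,
\[
\|\Xi_\beta-\Xi^d_\beta\|_{1+\beta^{-2}}\le\sum_n\big\|I_n(f_n)-\EE[I_n(f_n)\,|\,\zeta_1,\dots,\zeta_d]\big\|_2=:\delta_d,
\]
and $\delta_d\to0$ as $d\to\infty$. Let $c'=(1-c)/2$. For $d$ large we obtain
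\[
\PP\big[|\Xi_\beta-\Xi^d_\beta|>c'\big]\le(\delta_d/c')^{\beta^{-2}}.
\]
On the other hand, set $h=-\beta\sum_{i\le d}\zeta_ie_i$. It follows from \eqref{shift} that
\[
\Xi^d_\beta=\int\exp\Big\{-h(\gamma)-\tfrac12\beta^2\sum_{i\le d}e_i(\gamma)^2\Big\}\,m_N(d\gamma)\ge e^{-C_d\beta^2}\int e^{-h(\gamma)}\,m_N(d\gamma).
\]
For small $\beta$, the event $\Xi^d_\beta<1-c'$ therefore forces $\frac12\beta^2\sum_{i\le d}\zeta_i^2\ge A_N$. This has probability $\exp\{-(A_N+o(1))\beta^{-2}\}$. Letting $\beta\downarrow0$ and then $d\to\infty$ proves \eqref{weak}.
\end{proof}

\subsection{The lower bound in \eqref{goal}}

Fix $0<A'<A$ and $0<B'<B$. Choose finitely many disjoint compact intervals $J_j\subset\R\setminus\{0\}$, and numbers $0<c_j<\min_{J_j}\nu$, such that $\sum_j|J_j|\Lambda_t(c_j^2)\ge B'$.

Let $R$ be a large integer. We keep only the paths of the bridge that behave as follows, for some $j$ and some $s,s'\le t/3$. They stay in $[-1,1]$ until time $s$, jump into $RJ_j$, stay there until time $t-s'$, jump into $[x-1,x+1]$ and remain there. For $R\ge R_0$ the triple $(j,s,s')$ is determined by the path, and each of the two jumps has intensity at least $c_jR^{-1-\alpha}$. Apply the Ikeda--Watanabe formula \cite{IW} to the first half of the bridge and to the reversed second half. This gives
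\begin{equation}\label{three}
\Z(t,x)\ge R^{-1/b}\int_0^{t/3}\!\!\int_0^{t/3}M_s\,M'_{s'}\sum_jc_j^2\,Y_j(s,s')\,ds\,ds' .
\end{equation}
Here $M'$ is the analogue of $M$ at the point $(t,x)$, and $Y_j(s,s')$ is the partition function of $m^{t-s-s'}_{RJ_j}$ placed on the time interval $[s,t-s']$. The inequality is immediate for the regularized partition functions, whose weights factorize along the path, and it passes to the limit in $L^1$.

The processes $M$, $M'$ and $Y_j$ depend on the noise in disjoint regions, so they are independent. Let $\T'=\int_0^{t/3}M'_s\,ds$. On the event $\{q\T\T'\ge R^{1/b}\}$, Jensen's inequality and Lemma \ref{far}\,$a)$,\,$b)$ give
\[
\EE\big[e^{-q\Z(t,x)}\,\big|\,M,M'\big]\le\sup_{s,s'}\exp\Big\{-\sum_j\Gamma\big(c_j^2\,m^{t-s-s'}_{RJ_j}\big)\Big\}\le Ce^{-B'R}.
\]
This holds almost surely for all integers $R\ge R_0$ at once. The conditional expectation is therefore at most $C\exp\{-B'(q\T\T')^b\}$. Consequently
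\[
\EE\,e^{-q\Z(t,x)}\le C\,\big(\EE\,e^{A'\T^{-a}}\big)^2\exp\Big\{-\inf_{\tau,\tau'>0}\big[A'\tau^{-a}+A'\tau'^{-a}+B'(q\tau\tau')^b\big]\Big\}.
\]
The prefactor is finite by Lemma \ref{near}, and the infimum is attained at $\tau=\tau'$. Letting $A'\uparrow A$ and $B'\uparrow B$ gives the lower bound in \eqref{goal}.

\subsection{The upper bound in \eqref{goal}}

Let $\tau$ be the minimizer in \eqref{goal}, and put $R=(q\tau^2)^b$. Both $\tau^{-a}$ and $R$ are constant multiples of $q^\lambda$. Fix $\delta\in(0,t/4)$ and $\e\in(0,1)$. Let $\bar h$ be allowed in the definition of $A$, with $\frac12\|\bar h\|^2\le A+\delta$. Define
\[
h(s,z)=\max\big\{\bar h_\tau(s,z),\ |z/R|^{-1/3}\one_{\{|z|\le2\e R\}}\big\}\qquad\text{for }s\le2\delta,
\]
and $h=0$ afterwards. Then
\begin{equation}\label{cost}
\|h\|^2\le2(A+\delta)\tau^{-a}+C\e^{1/3}R,\qquad\int_0^\delta\|v^h(s)\|_1\,ds\le\tau .
\end{equation}

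Let $v=v^h(2\delta,\cdot)$, $\check v=v(x-\cdot)$ and $u=t-4\delta$. Condition on the noise in $[2\delta,t-2\delta]\times\R$. By \eqref{shift} and the Markov property, the conditional mean of $\Z(t,x)$ under $\PP_{h^*}$ is the partition function of $m^u_{v,\check v}$, placed on this time interval. The conditional form of Jensen's inequality gives
\begin{equation}\label{middle}
\Gamma(qP^t_{0,x})\le\|h\|^2+\Gamma(q\,m^u_{v,\check v}).
\end{equation}

For a function $w$ on $\R$, write $\widehat w(y)=\sqrt q\,w(Ry)$. Then $\widehat{\tau\nu}=\nu$ and $\|\widehat w\|=\tau^{-1}R^{1/2+\alpha}\|w\|$. Call $w$ \emph{negligible} if $\|\widehat w\|\to0$ as $q\to\infty$. Let $f=\nu\one_{\{|y|>\e\}}$. We claim that
\begin{equation}\label{profile}
\limsup_{q\to\infty}\|(\widehat v-f)_+\|\le E_\e,\qquad\text{where }E_\e^2=\int_{-\e}^{\e}\nu(y/2)^2\,e^{-\delta|2y|^{-1/3}}\,dy .
\end{equation}

\emph{Up to time $\delta$.} Use \eqref{jump} with $\rho=R^{0.9}$, and let $R_1=R^{0.95}$. By \eqref{doob}, the paths counted in $v_0(s)$ that leave $[-R_1,R_1]$ have mass at most $C\exp\{-R^{0.05}\}$. Let $v_1(s)$ be the contribution of the other paths. Because of the second term in $h$, we have $\|v_1(\delta)\|_1\le\exp\{-\delta R^{1/60}\}$. Also $v_0(\delta)\le g_\delta(0)$. Hence, up to a negligible function,
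\[
v^h(\delta)\le\tau\,\mu*\nu_\rho,\qquad\text{where }\mu=\frac1\tau\int_0^\delta v_1(s)*g_{\delta-s}\,ds .
\]
By \eqref{cost}, $\mu$ has mass at most $1$. Its mass outside $[-2R_1,2R_1]$ is at most $CR_1^{-\alpha}$. That part of $\mu$ contributes a negligible function, since $R^{1/2+\alpha}R_1^{-\alpha}\rho^{-1/2-\alpha}\to0$. So, up to a negligible function,
\[
v^h(\delta,z)\le w(z):=\tau\,\nu\big(\max\{|z|-2R_1,\ \rho\}\big).
\]

\emph{From time $\delta$ to time $2\delta$.} The killed evolution $\mathcal S$ over this interval has a non-negative kernel bounded by $g_\delta$. In particular it is a contraction on $L^2$, and it preserves negligibility. Write $w=w'+w''$, where $w'=w\one_{\{|z|\le\e R\}}$. First, $\mathcal Sw''\le g_\delta*w''$, and $\widehat{g_\delta*w''}\to f$ in $L^2$.

Next, the Cauchy--Schwarz inequality gives $\|\mathcal Sw'\|^2\le\int w'(z)^2\,\varsigma(z)\,dz$, where $\varsigma(z)$ is the probability of surviving from $z$. Put $r=\max\{|z|,4R_1\}$. A path from $z$ either moves by more than $r$ or stays in $[-2r,2r]$. So, for $|z|\le\e R$ and $R$ large,
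\[
\varsigma(z)\le Cr^{-\alpha}+\exp\{-\delta(2r/R)^{-1/3}\}.
\]
Since $\alpha>1$, the first term contributes at most $CR^{1+2\alpha}\rho^{-2-2\alpha}=o(1)$ to $\|\widehat{\mathcal Sw'}\|^2$. The second term contributes $o(1)$ on $\{|z|\le4R_1\}$. On the rest we have $w(z)\le\tau\nu(z/2)$, and it contributes at most $E_\e^2$. This proves \eqref{profile}.

The bound \eqref{profile} also holds for $\check v$, because $f$ is even and $x/R\to0$. By Lemma \ref{gamma} and Lemma \ref{far}\,$c)$,
\[
\limsup_{q\to\infty}R^{-1}\,\Gamma(q\,m^u_{v,\check v})\le\int\Lambda_{t-4\delta}(\nu^2)+2\|f\|E_\e+E_\e^2 .
\]
As $\e\downarrow0$, the norm $\|f\|$ grows like a power of $1/\e$, while $E_\e$ decays faster than every power. Insert this bound and \eqref{cost} into \eqref{middle}. Letting $\e\downarrow0$ and then $\delta\downarrow0$, with Lemma \ref{far}\,$b)$, gives the upper bound in \eqref{goal}. Theorem \ref{stable} is proved.\qed

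\section{Proof of Theorem \ref{light}}\label{sec-light}

Write $k(z)=(r-2c|z|^\chi)_+$. Fix $z_0$ such that $-\log\nu(z)\le2c|z|^\chi$ for $|z|>z_0$. Let $\varrho$ be the probability density proportional to $k\one_{\{|z|>z_0\}}$. As $r\to\infty$, we have $\|\varrho\|_\infty\asymp\|\varrho\|^2\asymp r^{-1/\chi}$ and $\int\varrho k\asymp r$.

Take $T'$ from Proposition \ref{key}, and let $s_0=r^{-N}$, where $N(1-\vartheta)>1/\chi$. We define a symmetric $Q$ as follows. The Gaussian part and the jumps of size at most $z_0$ keep their law. There is exactly one larger jump. It occurs at a uniform time in $[0,s_0]$, and its size has density $\varrho$. Then
\[
H(Q)\le C+\log\frac1{s_0}+\int\varrho\log\frac\varrho\nu\le\int\varrho(z)\,c|z|^\chi\,dz+o(r).
\]
Also $S(Q)=O(\log r)$, because $\gamma_{T'}$ has second moment $O(r^{2/\chi})$.

Consider the difference of two independent paths at time $s$. Its density is at most $Cg_{2s}(0)$ for $s\le s_0$, thanks to the unchanged part. It is at most $\|\varrho\|^2$ for $s>s_0$, thanks to the large jumps. So $Q^{\otimes2}[L]\le(1+o(1))T\|\varrho\|^2$, uniformly in the mollifier. Proposition \ref{key}, Fatou's lemma and Markov's inequality give
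\[
\log\PP[\Z(t,x)<e^{-r}]\le-(1-o(1))\,p\int\varrho k+(1+\e+o(1))\,p^2\,T\|\varrho\|^2 ,
\]
where the error terms do not depend on $p$. The best $p$ yields $-(1-o(1))\|k\|^2/(2t(1+\e))$.

Conversely, let $0<c'<c$, $0<T'<T$ and $k'(z)=(r-2c'|z|^\chi)_+$. Take $h=k'/(2T')$ on $[0,T']$, and $h=0$ afterwards. Let $X^*=\sup_{s\le T}|X_s|$. The function $e^{c'|z|^\chi}$ is submultiplicative, and it is integrable against the L\'evy measure outside $[-1,1]$. For such a function, $E\,e^{c'(X^*)^\chi}<\infty$ by \cite[Theorems 25.3 and 25.18]{Sa}. By \eqref{reflect},
\[
v^{h^*}(t,x)\le g_{2(T-T')}(0)\,\|v^h(T')\|_1^2\le C\big(E\,e^{-k'(X^*)/2}\big)^2\le Ce^{-r}.
\]
Hence $\Psi(r-C)\le\|k'\|^2/(4T')$. Apply the second inequality in \eqref{tail}, and let $c'\uparrow c$, $T'\uparrow T$ and $\e\downarrow0$.\qed

\section{Appendix: Overlap estimates}

\begin{lemma}\label{admissible}
The measures $P^u_y$, $P^u_{y,z}$ and $m^u_{f,f'}$ are admissible. So are finite mixtures of the $P^u_y$ with $u$ bounded, and all measures dominated by an admissible one.
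\end{lemma}

\begin{proof}
Let $G(l)=\int_0^\infty e^{-ls}g_{2s}(0)\,ds$, which tends to $0$ as $l\to\infty$. For $P^u_y$, integrating the space variables in turn gives $\|f_n\|^2\le e^{lu}G(l)^n$ for every $l>0$.

For the bridge, one of the $n+1$ time gaps has length at least $u/(n+1)$. We bound its kernel by $g_{u/(n+1)}(0)\le C(n+1)$ and integrate the others. This gives $\|f_n\|^2\le C(n+1)^3e^{lu}G(l)^n$.

For $m^u_{f,f'}$, use $\|g_s*f\|\le\|f\|$ and $\|g_s*f'\|_\infty^2\le g_{2s}(0)\|f'\|^2$. This gives $\|f_n\|^2\le\|f\|^2\|f'\|^2e^{lu}G(l)^n$.

Mixtures are handled by Minkowski's inequality, and the last claim is clear.
\end{proof}

If $\xi$ and $\xi'$ are independent with the same law, then for all $y\in\R$,
\begin{equation}\label{posdef}
E\,(\phi*\phi)(\xi-\xi'+y)\le E\,(\phi*\phi)(\xi-\xi').
\end{equation}
Indeed, the left side is the inner product of the function $E\phi(\cdot-\xi)$ with one of its translates.

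\begin{lemma}\label{overlap}
Let $\theta,\eta,d,\ell$ be as in Step 1 of the proof of Proposition \ref{key}, with $\ell\le1/2$. Put $\Delta=\theta/\eta$. Let $Y$ and $Y'$ be independent bridges of the process $(X_{\eta s})$ on $[0,\Delta]$, each going from $0$ to some point of $[-d,d]$. For paths $\sigma,\sigma'$ on $[0,\Delta]$, write $L=L(\sigma+Y,\sigma'+Y')$. There is an absolute constant $C_0\ge1$ such that the following holds for every mollifier.

$a)$ If $\sigma$ and $\sigma'$ are deterministic, then $E[Le^L]\le C_0\ell$.

$b)$ If $\sigma$ and $\sigma'$ are independent, identically distributed and independent of $(Y,Y')$, then
\[
E[Le^L]\le(1+C_0\ell)\,\bar L,\qquad\text{where }\bar L=E\,L(\sigma,\sigma').
\]
\end{lemma}

\begin{proof}
We have $Le^L=\sum_{j\ge1}j\,L^j/j!$, and
\begin{equation}\label{simplex}
\frac{E\,L^j}{j!}=\int_{0<s_1<\dots<s_j<\Delta}E\prod_{i=1}^j(\phi*\phi)\big(\sigma_{s_i}-\sigma'_{s_i}+Y_{s_i}-Y'_{s_i}\big)\,ds_1\cdots ds_j .
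\end{equation}
The times $s_i$ cut $[0,\Delta]$ into $j+1$ gaps. Single out one gap of length at least $\Delta/(2j)$. By \eqref{record}, its transition density is at most $g_{\theta/(2j)}(0)\le2j\,g_\theta(0)$. The normalizing constant of each bridge is at least $g_\theta(0)/2$. At the price of a factor $(4j)^2$, we may therefore let $Y$ and $Y'$ have independent unconditioned increments over the other $j$ gaps. They run forward from time $0$ on the left of the chosen gap, and backward from time $\Delta$ on its right.

Now integrate out the times one by one, starting next to the chosen gap and moving outwards. Each step uses the increments over one gap, of length $u$ say. It removes one factor $\phi*\phi$ at a cost of at most $\|\phi*\phi*g_{2\eta u}\|_\infty\le g_{2\eta u}(0)$, whatever $\sigma$ and $\sigma'$ are. Note that $\int_0^\Delta g_{2\eta u}(0)\,du=\ell$. Summing over the choice of the gap, we get
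\[
E\,L^j/j!\le16j^2(j+1)\,\ell^j .
\]
This proves $a)$.

For $b)$, the inequality \eqref{posdef} gives $E\,L\le\bar L$. Let $j\ge2$. On the part of \eqref{simplex} where $s_1\le\Delta/2$, the chosen gap can be taken among the last $j$. We remove the factors at $s_2,\dots,s_j$ as before. For the factor at $s_1$ we instead average over $\sigma$ and $\sigma'$, and use \eqref{posdef} to bound it by $E(\phi*\phi)(\sigma_{s_1}-\sigma'_{s_1})$. Integrating over $s_1$ and the $j-1$ gaps that were used, we find a contribution of at most $16j^3\ell^{j-1}\bar L$.

Where $s_1>\Delta/2$, we choose the first gap and treat the factor at $s_j$ in the same way. This contributes at most $16j^2\ell^{j-1}\bar L$. Altogether $E\,L^j/j!\le32j^3\ell^{j-1}\bar L$ for $j\ge2$, and $b)$ follows by summing over $j$.
\end{proof}

\end{document}
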